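\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}
\title[A quasi-polynomial bound in Wilson's theorem]{A quasi-polynomial bound in Wilson's decomposition theorem for arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Wilson, $K_v$ decomposes into copies of a given graph $G$ if $v$ satisfies two divisibility conditions and is large enough. For a general graph of order $k$, the known constructions require $v$ to be at least exponential in $k$.

We prove that $v\geq \exp(C\log^4k)$ suffices, where $C$ is an absolute constant. Thus the spectrum problem of every graph reduces to a quasi-polynomial range of orders. The result extends to complete multigraphs and to nearly complete graphs.

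For graphs of bounded degeneracy we obtain a polynomial bound.
\end{abstract}
\maketitle

\section{Introduction}
Graphs are finite and simple, and multigraphs have no loops. We write $\lambda K_v$ for the multigraph of order $v$ in which every two vertices are joined by $\lambda\geq1$ edges. The \emph{defect} of a graph is its order minus its minimum degree; for instance, $K_v$ has defect $1$. In the \emph{direct product} $H\times H'$, the vertices $(x,x')$ and $(y,y')$ are adjacent when $xy\in E(H)$ and $x'y'\in E(H')$.

We write $H=H_1\oplus\dots\oplus H_n$ if the edge-sets of the $H_i$ partition that of $H$. If all the $H_i$ are copies of a graph $G$, they form a \emph{$G$-decomposition}, and $H$ is \emph{$G$-decomposable}. We always assume, with no real loss, that $G$ has order $k\geq2$ and no isolated vertices. Let $e$ be its number of edges and $g$ the greatest common divisor of its degrees. A $G$-decomposable multigraph is \emph{$G$-divisible}: its number of edges is a multiple of $e$ and its degrees are multiples of $g$. For $\lambda K_v$ this reads
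\begin{equation}\label{nec}\tag{$\ast$}
\lambda v(v-1)\equiv0\pmod{2e}\qquad\text{and}\qquad \lambda(v-1)\equiv 0\pmod g.
\end{equation}

The \emph{spectrum problem} for $G$ asks for which $v$ the graph $K_v$ is $G$-decomposable. Wilson \cite{W} proved that \eqref{nec} is sufficient for all large $v$. This leaves a finite range of orders, and it is a basic question how long that range is. For some special graphs it is very short. Hoffman, Lindner and Rodger \cite{HLR} reduced the problem for cycles of odd length $\ell$ to the orders $v<3\ell$. Buratti, Pasotti and Traetta \cite{BPT} reduced it to $v<6\ell$ for odd $\ell$-suns, that is, $\ell$-cycles with a pendant edge at every vertex. They also suggested that reductions of this kind should exist for other graphs.

Much less is known in general. Wilson's theorem has been reproved and greatly extended by probabilistic and absorbing methods \cite{BKLO,GKLO,K1}. For $G=K_k$, explicit thresholds were given by Chang \cite{Ch} and by Keevash \cite{K2}, whose bound has the form $\exp(O(k^7\log k))$. For an arbitrary $G$, both the cyclotomic and the random constructions place the vertices of a copy of $G$ one at a time. Each vertex must satisfy up to $k-1$ essentially independent conditions, and so these methods need $v$ to be exponential in $k$. We are not aware of an earlier subexponential bound, valid for all $G$, even for the smallest order $v>1$ in the spectrum. Our main result gives a quasi-polynomial bound for the whole spectrum.

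\begin{thm}\label{main1}
There is an absolute constant $C$ with the following property. Let $G$ be a graph of order $k$, let $v_0=\exp(C\log^4k)$, and let $v\geq v_0$. Then
\begin{enumerate}
\item $\lambda K_v$ is $G$-decomposable if and only if \eqref{nec} holds;
\item every $G$-divisible graph of order $v$ and minimum degree at least $(1-1/v_0)v$ is $G$-decomposable.
\end{enumerate}
\end{thm}

We do not know whether $v_0$ can be taken polynomial in $k$ for all $G$. Recall that a graph is \emph{$d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbours. Our second result gives a polynomial bound for fixed $d$, and hence, for example, for all planar graphs.

\begin{thm}\label{main2}
There is an absolute constant $C$ such that, for every $d$-degenerate graph $G$ of order $k$, the conclusions of Theorem \ref{main1} hold with $v_0=k^{Cd}$.
\end{thm}

Section 2 collects some tools. In Section 3 we turn the problem of packing copies of $G$ into that of packing affine images of a subset of $\F_3^m$, and we show that a constant density can be reached in dimension $m^2$. This is the step that removes the exponential dependence on $k$. Section 4 provides absorbers with polynomial bounds. In Section 5 an identity on direct products makes the packing much more accurate, and in Section 6 a second use of direct products makes it exact, which proves Theorem \ref{main1}. Theorem \ref{main2} is proved in Section 7.

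\section{Preliminaries}
The graph $G$ is fixed from now on. All constants implied by the $O$-notation are absolute.

A \emph{transversal design} $\mathrm{TD}(a,h)$ is a $K_a$-decomposition of the complete multipartite graph with $a$ parts of size $h$. Chowla, Erd\H os and Straus \cite{CES} proved that, for large $h$, the maximum number of mutually orthogonal Latin squares of order $h$ is at least a fixed positive power of $h$. Hence there is an absolute integer $c_0\geq2$ such that a $\mathrm{TD}(a,h)$ exists whenever $a\geq2$ and $h\geq a^{c_0}$. Put
\[
a^+=a(a+2)^{c_0}+2a+2 .
\]
The first two lemmas are standard uses of transversal designs.

\begin{lem}\label{cliques}
Let $a\geq3$ and $n\geq a^+$. Both $K_n$ and $K_n$ minus an edge decompose into complete graphs of orders between $a$ and $a^+$.
\end{lem}
\begin{proof}
For $w\in\{0,2\}$ write $n=ah+c+w$ with $a\leq c<2a$. Then $h\geq(a+2)^{c_0}\geq2a$. Take a $\mathrm{TD}(a+2,h)$ and delete vertices so that two of its parts have sizes $c$ and $w$. The truncated blocks and the parts decompose $K_n$ into complete graphs. Apart from the part of size $w$, which we omit, their orders are at least $a$ and less than $n$. Those of order at least $a^+$ are decomposed further by induction on $n$.
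\end{proof}

Let $t=(k+1)^{c_0}$, and let $q=3^m$ be the least power of $3$ with $q\geq t^+$. Thus $k^3\leq q\leq k^{O(1)}$ and $m=O(\log k)$. A graph is \emph{thick} if it decomposes into complete graphs of order at least $t$. When a decomposition of a graph into complete graphs has been fixed, we call them \emph{lines}. By Lemma \ref{cliques},
\begin{equation}\label{oneedge}
\begin{array}{c}
\text{a union of lines of order at least $q$ remains thick}\\
\text{after deleting at most one edge from each line.}
\end{array}
\end{equation}

\begin{lem}\label{product}
If $H$ is $G$-decomposable and $H'$ is thick, then $H\times H'$ is $G$-decomposable. Moreover, if $a\geq t$ and $\chi:V(G)\to V(K_a)$ is injective, then some $G$-decomposition of $G\times K_a$ contains the copy $x\mapsto(x,\chi(x))$ of $G$.
\end{lem}
\begin{proof}
The direct product distributes over $\oplus$, so it suffices to prove the second assertion. In a $\mathrm{TD}(k+1,a)$, the blocks through one vertex of the last part partition the other $k$ parts. Index these parts by $V(G)$, and label each of them by $V(K_a)$ so that those blocks become the constant maps $V(G)\to V(K_a)$. The other blocks are then injective maps $\rho$. For $x\neq y$, each ordered pair of distinct vertices of $K_a$ equals $(\rho(x),\rho(y))$ for exactly one of them. So the copies $x\mapsto(x,\rho(x))$ decompose $G\times K_a$. After permuting $V(K_a)$, one of the maps $\rho$ is $\chi$.
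\end{proof}

Next we adapt a greedy embedding argument of \cite[Section 4]{BKLO}, so that each line is used at most once.

\begin{lem}\label{embed}
Let $b\geq2$, $0<\eta\leq1/(9b^3)$ and $n\geq1/\eta$. Let $\Lambda$ be a graph on an $n$-set $Y$, with defect at most $\eta n$, decomposed into lines of order at most $b$. Let $A$ be a graph on a disjoint union $U\cup W$, with $U$ independent, let $\cQ$ be a family of subsets of $U\cup W$ of size at most $b$, and let $\varphi:U\to Y$. Assume that
\begin{enumerate}
\item $|W|\leq\eta^3n^2$, and each vertex of $W$ has degree at most $b$ and lies in at most $b$ members of $\cQ$;
\item for each $y\in Y$, the degrees of the vertices in $\varphi^{-1}(y)$ sum to at most $\eta n$, and no two of these vertices have a common neighbour.
\end{enumerate}
Then $\varphi$ extends to a homomorphism $A\to\Lambda$ such that distinct edges are mapped into distinct lines, each point of $Y$ is on at most $4b\eta n$ of these lines, and $\varphi(w)\neq\varphi(w')$ whenever $w\in W$ and $w'\neq w$ lie in a common member of $\cQ$.
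\end{lem}
\begin{proof}
We place the vertices of $W$ one at a time. A line is \emph{used} once an edge is mapped into it. A point is \emph{heavy} if it is on at least $\eta n$ used lines or is the image of at least $\eta n$ vertices of $W$. By (1), there are never more than $(b^2+1)\eta^2n\leq\eta n$ heavy points.

We choose $\varphi(w)$ to be a point that is not heavy. We also require it to differ from the image of each placed vertex that is adjacent to $w$, has a common neighbour with $w$ in $W$, or lies with $w$ in a member of $\cQ$. These conditions exclude at most $\eta n+2b^2$ points. By (2) and the earlier choices, the placed neighbours of $w$ have distinct images. For each such image $p$ we further exclude
\begin{itemize}
\item the points not adjacent to $p$;
\item the points on a used line through $p$;
\item the points on a line joining $p$ to a heavy point other than $p$, or to the image of another placed neighbour of $w$.
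\end{itemize}
Any remaining choice sends the new edges into distinct unused lines.

When a point $y$ first becomes heavy, it is on at most $\eta n+b$ used lines. Any line through $y$ that is used later comes from an edge with an end mapped to $y$, and there are at most $\eta n+b(\eta n+1)$ such edges. So $y$ is never on more than $4b\eta n$ used lines. The number of points excluded at any step is therefore at most
\[
\eta n+2b^2+b\,(\eta n+4b^2\eta n+b\eta n+b^2)\leq8b^3\eta n<n,
\]
and the process can be completed.
\end{proof}

The last lemma of this section carries one dense packing over to all larger nearly complete graphs.

\begin{lem}\label{pack}
Let $b\geq q^+$ and $0<\varepsilon<1$, and suppose that some $G$-decomposable graph of order $u$ has defect at most $\varepsilon u$. Let $\Gamma$ be a graph of order $n\geq(3bu/\varepsilon)^4$ and defect at most $\varepsilon n$. Then $\Gamma$ has spanning subgraphs $\Gamma_1,\Gamma_2$ of defect at most $2b^3\varepsilon n$ such that $\Gamma_1$ decomposes into lines of orders between $q$ and $b$, and $\Gamma_2$ is $G$-decomposable.
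\end{lem}
\begin{proof}
In each case we first find a family $\cS$ of edge-disjoint subgraphs of $K_n$, of the required kind, whose union has defect at most $3\varepsilon n$, and such that any two vertices lie together in at most $u$ members. For $\Gamma_1$ this is Lemma \ref{cliques}. For $\Gamma_2$, replace each vertex of the given graph by $h=\lceil n/u\rceil$ independent vertices, and decompose each blown-up copy of $G$ by means of a $\mathrm{TD}(k,h)$. The defect is at most $2\varepsilon n$, and two vertices lie together in at most $u$ copies. Now delete $uh-n<u$ vertices and all copies meeting them. Each remaining vertex loses at most $ku^2\leq\varepsilon n$ edges.

Take a uniformly random bijection $V(K_n)\to V(\Gamma)$, and call an edge \emph{bad} if it is sent to a non-edge. Fix $x\in V(K_n)$, and let $J_x$ consist of the edges, not incident with $x$, of the members of $\cS$ through $x$. This graph has at most $b^2(n-1)/2$ edges and maximum degree at most $bu$. So the number of its bad edges has mean at most $b^2\varepsilon n/2$, and it changes by at most $2bu$ under a transposition. By the bounded differences inequality for permutations \cite{McD}, it exceeds its mean by $\varepsilon n$ with probability at most
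\[
\exp\big(-\varepsilon^2n/(8b^2u^2)\big)\leq \exp(-\sqrt n)<1/n .
\]
Also, at most $\varepsilon n$ bad edges are incident with $x$. Hence, for some bijection, every vertex lies in at most $b^2\varepsilon n$ members having a bad edge. Discarding all such members leaves defect at most $3\varepsilon n+b^3\varepsilon n\leq2b^3\varepsilon n$.
\end{proof}

\section{Constructing dense $G$-decomposable graphs}
Since $q\geq k^3$, we can greedily choose distinct elements $\alpha_x\in\F_q$, for $x\in V(G)$, so that distinct unordered pairs of vertices have distinct sums. Set
\[
S=\{\alpha_x+\alpha_y\mid xy\in E(G)\}.
\]
Given an $\F_q$-vector space $V$ and $\Sigma\subseteq V$, let $\langle\Sigma\rangle$ be the graph on $\F_q\times V$ in which $(i,p)$ and $(i',p')$ are adjacent when $i\neq i'$ and the \emph{slope} $(p-p')/(i-i')$ belongs to $\Sigma$. It is a union of parallel classes of affine lines. The chords of parabolas give it a second kind of decomposition.

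\begin{lem}\label{parabola}
If $\beta,\omega\in V$ and $\omega\neq0$, then $\langle\beta+S\omega\rangle$ is $G$-decomposable.
\end{lem}
\begin{proof}
Let $M\subset\F_q^*$ contain exactly one element of each pair $\{\mu,-\mu\}$. For $a\in\F_q$, $c\in V$ and $\mu\in M$, consider the copy of $G$ given by
\[
x\longmapsto\big(a+\mu\alpha_x,\ c+\mu\alpha_x\beta+\mu\alpha_x^2\omega\big).
\]
The image of an edge $xy$ has slope $\beta+(\alpha_x+\alpha_y)\omega$. Conversely, the slope of an edge of $\langle\beta+S\omega\rangle$ determines an edge $xy$ of $G$. Exactly one of the two ways of assigning its ends to $x$ and $y$ gives $\mu\in M$, and then $a$ and $c$ are determined.
\end{proof}

\begin{ex}
The proof works over any field of odd order. In $\F_7$, label the $3$-sun so that its triangle is $(0,1,2)$ and its pendant edges are $\{0,4\},\{1,5\},\{2,3\}$. Then $S=\F_7^*$, and we obtain a decomposition of $\langle S\rangle=K_7\times K_7$ into $147$ copies of the $3$-sun.
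\end{ex}

For the rest of the paper, $F$ denotes the graph $\langle S\rangle$ on $\F_q\times\F_q$. It is \emph{both $G$-decomposable and thick}, it has order $s=q^2$, and it is regular of degree $r=e(q-1)$.

We now want to fill most of $V$ with disjoint sets $\beta+S\omega$, although we know nothing about the structure of $S$. Identify $\F_q$ with $\F_3^m$ as an $\F_3$-space. A \emph{tile} in $\F_3^D$ is the image of $S$ under an injective affine map $\F_3^m\to\F_3^D$. The idea of adding dimensions in order to tile with an arbitrary set appears in Gruslys, Leader and Tan \cite{GLT}; here it is essential to add very few. We use many sets of coordinates with small intersections, a device familiar from Nisan and Wigderson \cite{NW}.

\begin{lem}\label{tiles}
There are disjoint tiles covering at least $1/32$ of the points of $\F_3^{m^2}$.
\end{lem}
\begin{proof}
View the points as $m\times m$ matrices $x=(x_{i,j})$. Put $\rho=|S|/3^m$ and $T=\lceil1/(16\rho)\rceil$. For $1\leq a\leq T$, choose a map $\sigma_a:\{1,\dots,m\}\to\{1,\dots,m\}$ and a vector $c_a\in\F_3^m$, all uniformly and independently, and define
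\[
\pi_a(x)=(x_{1,\sigma_a(1)},\dots,x_{m,\sigma_a(m)})+c_a .
\]
An \emph{$a$-cell} is a set of matrices obtained by fixing all entries outside the $m$ positions $(i,\sigma_a(i))$. The map $\pi_a$ restricts to an affine bijection from each $a$-cell $X$ onto $\F_3^m$, so $X\cap\pi_a^{-1}(S)$ is a tile. We keep this tile if
\[
\pi_{a'}(X)\cap S=\varnothing\quad\text{for all }a'\neq a .
\]
Kept tiles with the same index lie in different cells. A point $x$ of a kept tile of index $a$ has $\pi_{a'}(x)\notin S$ for $a'\neq a$, so it lies in no tile of another index. Hence the kept tiles are disjoint.

Fix $x$ and $a$. The event $\pi_a(x)\in S$ has probability $\rho$. Condition on a choice of $(\sigma_a,c_a)$ for which it occurs, and let $X$ be the $a$-cell containing $x$. Let $a'\neq a$. If $\sigma_{a'}$ agrees with $\sigma_a$ in exactly $j$ places, then $\pi_{a'}(X)$ is a uniformly random translate of a set of size $3^j$, and it meets $S$ with probability at most $3^j\rho$. The mean of $3^j$ is $(1+2/m)^m<8$. So the tile containing $x$ is discarded with conditional probability at most $8(T-1)\rho\leq1/2$.

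Summing over $a$, the point $x$ is covered with probability at least $T\rho/2\geq1/32$. Some outcome therefore covers at least this proportion of the points.
\end{proof}

\begin{lem}\label{slopes}
There are disjoint sets of the form $\beta+S\omega$, with $\omega\neq0$, that cover all of $\F_q^D$ except for a proportion at most $(31/32)^{\lfloor D/m^2\rfloor}$.
\end{lem}
\begin{proof}
The analogous statement for tiles in $\F_3^D$ follows by induction on $D$. Indeed, for $D\geq m^2$, write $\F_3^D=\F_3^{m^2}\times\F_3^{D-m^2}$. Use the same packing from Lemma \ref{tiles} in every layer $\F_3^{m^2}\times\{y\}$, and apply induction to $\{x\}\times\F_3^{D-m^2}$ for each uncovered $x$.

Let $\tau:\F_q^D\to\F_3^D$ be the coordinatewise trace. Its fibres have equal size, and every $\F_3$-linear map $\F_q\to\F_3^D$ has the form $\alpha\mapsto\tau(\alpha\omega)$ with $\omega\in\F_q^D$. Thus every tile is a set $c+\tau(S\omega)$, where $\alpha\mapsto\tau(\alpha\omega)$ is injective. Its preimage under $\tau$ is the disjoint union of the sets $\beta+S\omega$ with $\beta\in\tau^{-1}(c)$.
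\end{proof}

\begin{prop}\label{dense}
For $D\geq2$, some union of parallel classes of lines of the affine space $\F_q^D$ is a $G$-decomposable graph of defect at most $2(31/32)^{\lfloor D/(2m^2)\rfloor}q^D$.
\end{prop}
\begin{proof}
The pairs of points that first differ in coordinate $i$ form $q^{i-1}$ disjoint copies of $\langle\F_q^{D-i}\rangle$. For each $i\leq D/2$, apply Lemmas \ref{slopes} and \ref{parabola}, with the same slopes in all these copies. We obtain a $G$-decomposable union of parallel classes. The proportion of points not adjacent to a given one is at most $(31/32)^{\lfloor D/(2m^2)\rfloor}+q^{-\lfloor D/2\rfloor}$.
\end{proof}

\section{Absorbers for divisible multigraphs}
The constructions in this section follow known patterns. Signed decompositions go back to Graver and Jurkat \cite{GJ} and to Wilson, and Keevash \cite{K1,K2} converts them into true decompositions. Replacing an edge by a copy of $F$ minus an edge, transforming a graph into a copy of itself, and passing from $G$ to a regular graph are ideas of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. We give full proofs because we need polynomial bounds and some extra properties.

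We identify a multigraph with the formal sum of its edges, and write $xN$ for the star joining $x$ to a set $N$. Given a multigraph $L$, we call its vertices \emph{old} and all others \emph{new}. New vertices are always taken distinct from those introduced earlier.

A \emph{$G$-solution} for $L$ is a pair $(\cN,\cP)$ of families of copies of $G$ such that
\[
L+\sum\cN=\sum\cP .
\]
It is \emph{bounded} if the two families have at most $k^{O(1)}|E(L)|$ members, each old vertex $x$ lies in at most $k^{O(1)}\deg_L(x)$ of them, and each new vertex lies in at most $k^{O(1)}$ of them. A bounded $G$-solution is a \emph{$G$-absorber} if
\begin{itemize}
\item[(A1)] $A=\sum\cN$ is a simple graph, and no member of $\cN$ has two old vertices;
\item[(A2)] any two old vertices with a common neighbour in $A$ are adjacent in $L$.
\end{itemize}
We use the same terms with $F$ in place of $G$.

\begin{lem}\label{signed}
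Every $F$-divisible multigraph $L$ has a bounded $F$-solution in which two old vertices lie in a common member only if they are adjacent in $L$.
\end{lem}
\begin{proof}
We must write $L$ as a signed sum of copies of $F$. For four distinct vertices, call $[x,y,x',y']=xy-yx'+x'y'-y'x$ a \emph{quadrangle}. Fix an edge of $F$ and place the other $s-2$ vertices of $F$ on new vertices. Let $Q(x,y)$ be the copy obtained by placing the ends of that edge at $x$ and $y$, in this order. Then
\begin{equation}\label{quad}
[x,y,x',y']=Q(x,y)-Q(x',y)+Q(x',y')-Q(x,y').
\end{equation}

Let $L'$ consist of $|E(L)|/|E(F)|$ disjoint copies of $F$ on new vertices. It has $2|E(L)|/r$ vertices, so there is a map $\rho:V(L')\to V(L)$ taking each value $x$ exactly $\deg_L(x)/r$ times. For $w\in V(L')$, take a copy $Q_w$ of $F$ on $w$ and $s-1$ new vertices. Let $N_w$ be the neighbourhood of $w$ in it, and obtain $Q'_w$ from $Q_w$ by replacing $w$ with $\rho(w)$. It remains to deal with
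\[
L-L'+\sum_w(Q_w-Q'_w)=\Big(L+\sum_w wN_w\Big)-\Big(L'+\sum_w\rho(w)N_w\Big).
\]
The two bracketed multigraphs have the same degree at every vertex, and no pair is joined in both. Hence their edges split into closed trails $x_0x_1\dots x_{2\ell-1}x_0$, with $\ell\geq2$, that alternate between them. For each trail take new vertices $y_0,\dots,y_{2\ell-1}$. With subscripts modulo $2\ell$, we have
\begin{align*}
\sum_{i=0}^{2\ell-1}(-1)^ix_ix_{i+1}={}&\sum_{i=0}^{2\ell-1}(-1)^i[x_i,x_{i+1},y_{i+1},y_i]\\
&-\sum_{i=0}^{\ell-2}(-1)^i[y_i,y_{i+1},y_{2\ell-2-i},y_{2\ell-1-i}],
\end{align*}
and \eqref{quad} completes the signed sum.

The trails have $6|E(L)|$ edges in all. Each passage of a trail through a vertex puts that vertex in two quadrangles, and each $y_i$ is in at most four. So the solution is bounded. A copy has two old vertices only if they are consecutive on a trail, in which case they are adjacent in $L$.
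\end{proof}

\begin{lem}\label{transfer}
Let $J$ and $J'$ be vertex-disjoint isomorphic graphs whose degrees are multiples of $r$. There are families $\cT=\cT(J,J')$ and $\cT'=\cT'(J,J')$, each of at most $4s|E(J)|$ copies of $F$, such that
\[
J+\sum\cT=J'+\sum\cT'.
\]
Their vertices outside $J$ and $J'$ are new. The members of $\cT$ are edge-disjoint, none contains two vertices of $J$, and none contains two non-adjacent vertices of $J'$.
\end{lem}
\begin{proof}
We first replace a star $xN$ by a star $yN$, where $|N|=r$ and $x,y\notin N$ are distinct. Fix $a\in V(F)$ and a Latin square of order $s-1$ with symbols $V(F)\setminus\{a\}$. In the first column, identify with $N$ the $r$ cells whose symbols are adjacent to $a$. Regard all other cells as new vertices. For a row or column $X$, let $X^x$ be the copy of $F$ with $a$ placed at $x$ and every other symbol placed at its cell in $X$; define $X^y$ likewise. The sum of $X^y-X^x$ over the rows equals its sum over the columns, and the first column contributes $yN-xN$. Therefore
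\begin{equation}\label{switch}
xN+\sum_{R}R^y+\sum_{X}X^x=yN+\sum_{R}R^x+\sum_{X}X^y,
\end{equation}
where $R$ runs over the rows and $X$ over the columns other than the first. Any two copies on the left share only one vertex. If one of them contains two vertices of $N\cup\{x,y\}$, these are $y$ and a vertex of $N$.

Let $x_1,\dots,x_p$ be the vertices of $J$, and $x'_1,\dots,x'_p$ the corresponding vertices of $J'$. For $i=1,\dots,p$, replace $x_i$ by $x'_i$ in the current graph. To do so, split its neighbourhood into $r$-sets and apply \eqref{switch} to each of them. Adding these identities gives $\cT$ and $\cT'$. A pair of vertices of $J\cup J'$ that lies in a member of $\cT$ is either $x'_ix_j$ with $i<j$, or $x'_ix'_j$ with $j<i$, where $x_ix_j\in E(J)$. Each such pair occurs only once, and the assertions follow.
\end{proof}

\begin{lem}\label{Fabs}
Every $F$-divisible multigraph $L$ has an $F$-absorber.
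\end{lem}
\begin{proof}
Take $(\cN_0,\cP_0)$ from Lemma \ref{signed} and put $M=L+\sum\cN_0=\sum\cP_0$. We distinguish parallel edges, so that these two sums are partitions of $E(M)$. For each edge $f$ of $M$, take a copy $F_f$ of $F$ that contains $f$ and has $s-2$ new vertices. For $X\subseteq M$ put $X^*=\sum_{f\in E(X)}(F_f-f)$. Then $X+X^*$ is $F$-decomposable, and $M^*$ is a simple graph in which $V(M)$ is independent.

For a member $Q$ of $\cN_0$ or $\cP_0$, the degrees of $Q^*$ are $r$ and $r(r-1)$. Take a duplicate $\widehat Q+\widehat Q^*=\sum_{f\in E(Q)}\widehat F_f$ of $Q+Q^*$ on new vertices, separately for each $Q$. For $P\in\cP_0$ and $N\in\cN_0$ define
\[
\cN_P=\{\widehat F_f\mid f\in E(P)\}\cup\cT(\widehat P^*,P^*),\qquad
\cN_N=\{\widehat N\}\cup\cT(N^*,\widehat N^*),
\]
and let $\cN$ be the union of all these families. Lemma \ref{transfer} gives
\begin{align*}
\sum\cN_P&=P^*+\widehat P+\sum\cT'(\widehat P^*,P^*),\\
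N^*+\sum\cN_N&=\sum_{f\in E(N)}\widehat F_f+\sum\cT'(N^*,\widehat N^*).
\end{align*}
Since $\sum_PP^*=L^*+\sum_NN^*$ and $L+L^*=\sum_{f\in E(L)}F_f$, these identities express $L+\sum\cN$ as the sum of a family $\cP$ of copies of $F$. Each $Q$ contributes $k^{O(1)}$ copies, which use only vertices of $Q^*$ and vertices private to $Q$. Hence $(\cN,\cP)$ is bounded.

By Lemma \ref{transfer}, each family $\cN_Q$ is edge-disjoint; for $Q=N$ we use that $V(\widehat N)$ is independent in $\widehat N^*$. If a member of $\cN_Q$ contains two vertices of $M^*$, then $Q\in\cP_0$ and these vertices are adjacent in $Q^*$. As the graphs $P^*$ are edge-disjoint and $V(M)$ is independent in $M^*$, we get (A1).

Finally, let $w$ be a common neighbour in $\sum\cN$ of two old vertices $x,x'$. If $w$ is private to $Q$, then $x,x'\in V(Q)$. Otherwise $wx$ and $wx'$ are edges of $M^*$, so $x$ and $x'$ are the ends of an edge of $M$. In both cases $x$ and $x'$ lie in a common member of $\cN_0$ or $\cP_0$, and (A2) follows from Lemma \ref{signed}.
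\end{proof}

\begin{lem}\label{Gabs}
Every $G$-divisible multigraph $L$ has a $G$-absorber.
\end{lem}
\begin{proof}
We may assume that $L$ has an edge. Fix a $G$-decomposition of $F$, a member $G_0$ of it, and a vertex $a$ of degree $j$ in $G_0$. Split $a$ into two vertices $x$ and $y$, using $x$ in $G_0$ and $y$ in all other members. We call the resulting graph a \emph{shifter} from $x$ to $y$. It has $|E(F)|$ edges, the degrees of $x$ and $y$ are $j$ and $r-j$, and all other degrees are $r$. The vertices $x$ and $y$ have no common neighbour and lie in no common member of the decomposition.

Add to $L$ fewer than $|E(F)|$ disjoint copies of $G$, on new vertices, so that the number of edges becomes a multiple of $|E(F)|$. Let $x_1,\dots,x_p$ be the non-isolated vertices of the result. The degrees of $G$ generate the subgroup $g\Z_r$ of $\Z_r$, so each element of this subgroup is a sum of fewer than $r$ of them. For $i=1,\dots,p-1$ we can therefore make the degree of $x_i$ a multiple of $r$ by adding fewer than $r$ shifters from $x_i$ to $x_{i+1}$, with all their other vertices new. The degree of $x_p$ is then also a multiple of $r$, because the degree sum is a multiple of $2|E(F)|=rs$.

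We have obtained an $F$-divisible multigraph $L_1=L+\sum\cN_1$, where $\cN_1$ is an edge-disjoint family of copies of $G$. Take an $F$-absorber for $L_1$, decompose all its members into copies of $G$, and add $\cN_1$ to the first family. The result is a bounded $G$-solution for $L$. Conditions (A1) and (A2) hold for $\cN_1$. The $F$-absorber adds no edge inside $V(L_1)$, and $L_1$ has the same edges as $L$ inside $V(L)$. So both conditions hold for the whole solution.
\end{proof}

We now fix $b=k^{O(1)}$, with $b\geq q^+\geq s$, so large that the absorbers of Lemmas \ref{Fabs} and \ref{Gabs} satisfy
\begin{itemize}
\item[(A3)] there are at most $b|E(L)|$ new vertices; each of them has degree at most $b$ in $A$ and lies in at most $b$ members of $\cN\cup\cP$; each old vertex $x$ has degree at most $b\deg_L(x)$ in $A$.
\end{itemize}
We also put $\theta=1/(9b^3)$.

\section{$G$-decompositions of $H\times H$}
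A \emph{scaffold} of order $z$ is a decomposition of $K_z$ into lines of orders between $q$ and $b$, together with a $G$-decomposable union $\Phi$ of some of these lines that has defect at most $\theta^4z$. Since a defect is at least $1$, we have $z\geq\theta^{-4}$.

By Proposition \ref{dense}, there is an integer
\[
D_0=O(m^2\log(1/\theta))=O(\log^3k)
\]
such that, for every $D\geq D_0$, the affine space $\F_q^D$ carries a scaffold whose graph $\Phi$ is a union of parallel classes. We use it to obtain packings whose defect is roughly the square root of their order.

\begin{prop}\label{square}
If $D\geq D_0$ and $n=q^D$, then there is a $G$-decomposable graph of order $n^2$ and defect at most $2b^3n$.
\end{prop}
\begin{proof}
Let $\Phi$ be as above. Among the parallel classes not in $\Phi$, discard fewer than $2|E(F)|\leq b^2$ so that the number of remaining ones is a multiple of $2|E(F)|$. Their union $R$ is thick and $F$-divisible, and its degree is at most $\theta^4n$. The graph $H=\Phi\oplus R$ has defect at most $b^3$. Thus $H\times H$ has defect at most $2b^3n$, and we claim that it is $G$-decomposable.

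Take an $F$-absorber $(\cN,\cP)$ for $R$. Apply Lemma \ref{embed} to $\sum\cN$, with $\Lambda=\Phi$, $\eta=\theta$, the identity map on the old vertices, and $\cQ$ consisting of the vertex-sets of the members of $\cN\cup\cP$. Its hypotheses hold by (A3). Every member is mapped injectively. So, if $A\subseteq\Phi$ now denotes the image of $\sum\cN$, both $A$ and $R\oplus A$ are $F$-decomposable. Write $\Phi=A\oplus B$; then $B$ is thick by \eqref{oneedge}. Recalling the two decompositions of $F$, we see that
\[
\begin{array}{ll}
R,\ A,\ B&\text{are thick},\\
A,\ R\oplus A,\ A\oplus B&\text{are $G$-decomposable}.
\end{array}
\]
Since $H=R\oplus A\oplus B$, the graph $H\times H$ splits into nine products, which we group as follows:
\begin{align*}
H\times H={}&\big((R\oplus A)\times R\big)\oplus\big(R\times(A\oplus B)\big)\oplus\big((A\oplus B)\times B\big)\\
&\oplus\big(B\times(R\oplus A)\big)\oplus(A\times A).
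\end{align*}
In each of the five terms, one factor is thick and the other is $G$-decomposable. Lemma \ref{product} proves the claim.
\end{proof}

\section{A scaffold and a dense packing are sufficient}
In the next two propositions we assume that
\begin{equation}\label{hyp}
\begin{array}{c}
\text{there is a scaffold of order $z$, and there is a $G$-decomposable}\\
\text{graph of order $u$ and defect at most $z^{-41}u$.}
\end{array}
\end{equation}
In particular, $u\geq z^{41}$ and $z\geq(9b^3)^4$. Let $Z$ be the vertex-set of the scaffold, $\Phi$ its graph, and $\overline\Phi$ the complement of $\Phi$. Being a union of lines, $\overline\Phi$ is thick. We start with graphs on a set $Y\times Z$, whose subsets $\{y\}\times Z$ we call \emph{fibres}.

\begin{prop}\label{fibres}
Assume \eqref{hyp}. Let $H$ be a $G$-divisible graph on $Y\times Z$, of order $v\geq u^{10}$ and defect at most $z^{-6}v$, with no edge inside a fibre. Then $H$ is $G$-decomposable.
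\end{prop}
\begin{proof}
Put $n=|Y|$. Let $\Gamma$ be the graph on $Y$ in which two points are adjacent if their fibres are completely joined in $H$. Its defect is at most $z\cdot z^{-6}v=z^{-4}n$. Let $\Gamma_1$ and $\Gamma_2$ be given by Lemma \ref{pack} with $\varepsilon=z^{-4}$, and let $\Gamma_2^{(p)}$ be the copy of $\Gamma_2$ on $Y\times\{p\}$. Define $L$ by
\[
H=(\Gamma_1\times\Phi)\oplus(\Gamma_2\times\overline\Phi)\oplus\Big(\bigoplus_{p\in Z}\Gamma_2^{(p)}\Big)\oplus L .
\]
The first three terms are $G$-decomposable by Lemma \ref{product}, so $L$ is $G$-divisible. No edge of $L$ lies over an edge common to $\Gamma_1$ and $\Gamma_2$. Hence the maximum degree of $L$ is at most
\[
z\cdot4b^3z^{-4}n\leq\theta^3z^{-2}n .
\]
It suffices to decompose $(\Gamma_1\times\Phi)\oplus L$. Take a $G$-absorber $(\cN,\cP)$ for $L$, with $A=\sum\cN$. Let $\varphi$ and $\chi$ be the projections of the old vertices onto $Y$ and $Z$, respectively. We extend these two maps separately to the new vertices.

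To extend $\varphi$, apply Lemma \ref{embed} with $\Lambda=\Gamma_1$, $\eta=\theta$, and $\cQ$ consisting of the vertex-sets of the members of $\cN\cup\cP$. By (A3), there are at most $b\cdot zn\cdot\theta^3z^{-2}n\leq\theta^3n^2$ new vertices, and the degrees in $A$ of the vertices of a fibre sum to at most $zb\cdot\theta^3z^{-2}n\leq\theta n$. By (A2), no two vertices of a fibre have a common neighbour. So the lemma applies. In view of (A1), each $\varphi(N)$ with $N\in\cN$ is a copy of $G$, and \eqref{oneedge} gives
\begin{equation}\label{split}
\Gamma_1=B\oplus\bigoplus_{N\in\cN}\varphi(N),\qquad\text{with $B$ thick}.
\end{equation}

Call a subset of $Z$ an \emph{arc} if its points are pairwise adjacent in $\Phi$ and no three are on a line. Given an arc with fewer than $t$ points, all but at most $t\theta^4z+t^2b<z/b$ points of $Z$ extend it to a larger arc. Each member of $\cN$ has at most one old vertex, and each new vertex lies in at most $b$ members. We can therefore extend $\chi$ greedily so that it maps every $N\in\cN$ injectively onto an arc.

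Put $\psi(x)=(\varphi(x),\chi(x))$. This map fixes the old vertices, and it is injective on every member of $\cN\cup\cP$ by the choice of $\cQ$. Given $N\in\cN$, extend $\chi(V(N))$ to an arc with $t$ points, and let $K$ be the complete graph on this arc. By \eqref{oneedge}, we have $\Phi=K\oplus\Phi'$ with $\Phi'$ thick. By Lemma \ref{product}, the graph
\[
\varphi(N)\times\Phi=(\varphi(N)\times K)\oplus(\varphi(N)\times\Phi')
\]
has a $G$-decomposition containing $\psi(N)$. The graph $B\times\Phi$ is also $G$-decomposable, this time because $B$ is thick and $\Phi$ is $G$-decomposable.

By \eqref{split}, then, $\Gamma_1\times\Phi$ has a $G$-decomposition containing all the $\psi(N)$ as distinct members. Since
\[
L+\sum_{N\in\cN}\psi(N)=\sum_{P\in\cP}\psi(P),
\]
replacing these members by the $\psi(P)$ gives a $G$-decomposition of $(\Gamma_1\times\Phi)\oplus L$.
\end{proof}

To reach all orders we use the theorem of Sauer and Spencer \cite{SS}: two graphs of order $n$ whose maximum degrees satisfy $2\Delta_1\Delta_2<n$ have edge-disjoint copies in $K_n$.

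\begin{prop}\label{reduction}
Assume \eqref{hyp} and let $v\geq u^{11}$. Then $\lambda K_v$ is $G$-decomposable whenever it is $G$-divisible, and so is every $G$-divisible graph of order $v$ and defect at most $z^{-40}v$.
\end{prop}
\begin{proof}
The injective maps $\rho$ in the proof of Lemma \ref{product}, with $a=v$, give a $G$-decomposition of $2eK_v$. So we may assume that $\lambda\leq2e$. Apply Lemma \ref{pack} with $\varepsilon=z^{-41}$ to $\lambda-1$ of the copies of $K_v$, and remove the resulting copies of $G$. What is left of these $\lambda-1$ complete graphs has maximum degree at most $4eb^3z^{-41}v\leq z^{-40}v$. Thus, for both assertions, it suffices to decompose a $G$-divisible multigraph $H_0+L_0$ of order $v$, where $H_0$ is simple, and the defect of $H_0$ and the maximum degree of $L_0$ are at most $z^{-40}v$.

Partition the vertices into fibres of size $z$ and a set $X$ with $|X|<z$. We remove copies of $G$ in two steps. In both we use Lemma \ref{embed} with single edges as lines, the identity map on $U$, and $\cQ$ given by the copies to be embedded.

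\emph{Step 1.} Move to $L_0$ all edges of $H_0$ inside $X$ or inside a fibre. The two bounds become $2z^{-40}v$. Extend each edge of $L_0$ to a copy of $G$ with $k-2$ new vertices. There are at most $kz^{-40}v^2$ new vertices, and each old vertex receives at most $2kz^{-40}v$ edges. Hence Lemma \ref{embed}, with $\eta=z^{-10}$, embeds the added edges in $H_0$. Removing the resulting copies of $G$ leaves a simple $G$-divisible graph $H_1$ in which $X$ and the fibres are independent. Its defect is at most $2z^{-40}v+4bz^{-10}v\leq z^{-9}v$.

\emph{Step 2.} Consider the vertices $x\in X$ in turn. The degree of $x$ in $H_1$ is a multiple of $g$ larger than $k^2$. So it equals $\sum_i\deg_G(a_i)$ for some sequence of vertices $a_i$ of $G$. Let $J_x$ be the disjoint union of the subgraphs of $G$ induced on the neighbourhoods of the $a_i$. Reserve a copy of $J_x$ in $H_1$ that spans the neighbourhood of $x$ and avoids the edges reserved earlier. This is possible by the theorem of Sauer and Spencer, since
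\[
2k(z^{-9}v+zk)<v/2\leq\deg_{H_1}(x).
\]
For each $i$ we now have a partial copy of $G$, with $a_i$ placed at $x$ and all neighbours of $a_i$ placed as well. Complete it with new vertices. This creates at most $kzv$ new vertices in all, none of them adjacent to $X$, and at most $zk$ added edges at each old vertex.

Put $v'=v-|X|$. The unreserved edges of $H_1-X$ form a graph of defect at most $z^{-8}v'$, and Lemma \ref{embed}, with $\eta=z^{-8}$, embeds the added edges in it. The resulting copies of $G$ are edge-disjoint and cover all edges at $X$. After removing them and $X$, we are left with a $G$-divisible graph of order $v'\geq u^{10}$ and defect at most $(1+4b)z^{-8}v'\leq z^{-6}v'$. Its fibres are independent, so Proposition \ref{fibres} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
There is a scaffold of order $z=q^{D_0}$. Proposition \ref{square}, with $D=42D_0$, gives a $G$-decomposable graph of order $u=z^{84}$ and defect at most $2b^3z^{42}\leq z^{-41}u$. So \eqref{hyp} holds. By Proposition \ref{reduction}, both conclusions hold for any $v_0\geq u^{11}=z^{924}$. Finally, $\log z=D_0\log q=O(\log^4k)$.
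\end{proof}

\section{Graphs of bounded degeneracy}
The only step above whose cost is more than polynomial is the construction of a scaffold. For sparse graphs we can use Wilson's cyclotomic construction \cite{W} instead. We combine it with Weil's bound, as Buratti and Pasotti do in \cite{BP}.

\begin{lem}\label{cyclotomic}
If $G$ is $d$-degenerate and $n\geq k^{10d}$ is a prime power with $n\equiv1\pmod{2e}$, then $K_n$ is $G$-decomposable.
\end{lem}
\begin{proof}
Let $C_0$ be the subgroup of index $e$ in $\F_n^*$, which contains $-1$, and assign its cosets bijectively to the edges of $G$. Take $j\leq d$ distinct elements $\gamma_i\in\F_n$. By Weil's bound on multiplicative character sums \cite[Theorem 5.41]{LN}, the number of $\gamma$ for which each $\gamma-\gamma_i$ lies in a prescribed coset is at least $n/e^j-j\sqrt n-j$. This exceeds $k$. Following a degeneracy ordering, we can therefore give the vertices distinct labels $\gamma_x$ so that $\gamma_x-\gamma_y$ lies in the coset assigned to $xy$, for every edge $xy$. The copies $x\mapsto a+\mu\gamma_x$, where $a\in\F_n$ and $\mu$ runs over representatives of $C_0/\{\pm1\}$, decompose $K_n$.
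\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Linnik's theorem \cite{Li}, there is a prime $p\equiv1\pmod{2e}$ with $p\leq k^{O(1)}$. Let $z$ be the least power of $p$ that is at least $\max\{k^{10d},\theta^{-4}\}$, so that $z\leq k^{O(d)}$. By Lemmas \ref{cliques} and \ref{cyclotomic}, there is a scaffold of order $z$ with $\Phi=K_z$. For $u=z^{41}$, the graph $K_u$ is $G$-decomposable by Lemma \ref{cyclotomic}, and its defect is $1=z^{-41}u$. Thus \eqref{hyp} holds, and Proposition \ref{reduction} gives the result for any $v_0\geq u^{11}=k^{O(d)}$.
\end{proof}

\end{document}
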